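# The mean-field limit of Newtonian point particles for all sub-Coulomb forces in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Vlasov equation from deterministic Newtonian dynamics in $\mathbb R^3$ for pair forces of size $|x|^{-\alpha}$, for every $\alpha<2$. There is no cutoff, no noise and no sign condition. The previously known range was $\alpha<1.670\ldots$. We control every trajectory and obtain the mean error $N^{-1/2+\varepsilon}$. The result holds until the Vlasov characteristics refocus. This gives an explicit $N$-independent time for large data, and every finite time for weak coupling. The Coulomb case $\alpha=2$ is not reached.

## 1. Introduction

Consider particles $z_i=(x_i,v_i)\in\mathbb R^6$, initially independent with density $f_0$, that evolve by
$$\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j).\tag{1}$$
The mean-field problem is to show that they follow the Vlasov equation
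$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\quad \rho=\int f\,dv.\tag{2}$$

### Previous results

Lipschitz forces were treated in [3, 5]. For forces of size $|x|^{-\alpha}$ in three dimensions, without cutoff or noise, the known ranges are as follows.

| Work | Range |
|---|---|
| Hauray–Jabin [10] | $\alpha<1$ |
| Graß [9], with control of all trajectories | $\alpha\le 4/3$ |
| Bresch–Duerinckx–Jabin [4] | $\alpha<3/2$ |
| Duerinckx–Jabin [6] | $\alpha<\frac32+\frac{19-\sqrt{265}}{16}\approx1.670$ |

Stronger singularities have required a change of the dynamics. Nam and Nguyen [15] reach all $\alpha<2$ by adding a vanishing Brownian noise, and they state its removal as an important open question. The Coulomb force has been treated with a fixed noise [8, 11]. It has also been treated with cutoffs slightly larger than $N^{-1/3}$, $N^{-7/18}$ and $N^{-5/12}$ [13, 9, 7].

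### The result

We make three assumptions.

**(K)** $K\in C^2(\mathbb R^3\setminus\{0\})$ and $|\nabla^kK(x)|\le C_K|x|^{-\alpha-k}$ for $k=0,1,2$, where $3/2<\alpha<2$.

**(D)** $f_0$ is a compactly supported probability density, $f_0^{1/3}$ is Lipschitz, and $f$ is a bounded solution of (2) with bounded support on $[0,T]$.

Since $\nabla K$ is locally integrable, $\nabla E$ is then bounded and uniformly continuous in $x$. Let $\bar z_i=(\bar x_i,\bar v_i)$ be the characteristic of (2) that starts at $z_i(0)$.

**(NF)** *No refocusing.* There is $c>0$ such that, for any two characteristics starting in a fixed neighbourhood of $\operatorname{supp}f_0$, the difference $y$ of their positions satisfies
$$|y(s)|+|y(t)|\ge c\,|t-s|\,|\dot y(s)|\qquad(s,t\in[0,T]).$$

**Theorem 1.** *Assume (K), (D) and (NF). For every $\varepsilon>0$ there is $c>0$ such that, for large $N$, the following holds with probability at least $1-N^{-c}$. The solution of (1) exists on $[0,T]$ without collisions, and*
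$$\frac1N\sum_i\sup_{t\le T}|z_i(t)-\bar z_i(t)|\le N^{-1/2+\varepsilon},\qquad \max_i\sup_{t\le T}|z_i(t)-\bar z_i(t)|\le N^{\alpha-2+\varepsilon}.$$

The $\bar z_i$ are independent and $\bar z_i(t)$ has law $f(t)$. The theorem therefore gives propagation of chaos on path space and convergence of the empirical measure to $f$.

The first exponent is the central-limit scale. The second is the deflection produced by the closest expected encounter, at distance $1/N$. Only the values of $K$ on a bounded set matter, so weaker singularities are covered by taking $\alpha$ close to $3/2$.

The duality results [4, 6, 15] do not need (NF), and they allow rougher kernels. What is new here is the deterministic limit in the whole sub-Coulomb range, together with the trajectory estimates.

**When (NF) holds.** Either of the following conditions suffices:
$$T^2\|\nabla E\|_\infty<\pi^2,\qquad\text{or}\qquad\int_0^Tt\,\|\nabla E(t)\|_\infty\,dt<1.$$
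To see this, subtract from $y$ its affine interpolant on $[s,t]$ and use $|\ddot y|\le\|\nabla E\|\,|y|$. Wirtinger's inequality in the first case, and the Dirichlet Green function in the second, give $\sup_{[s,t]}|y|\le C(|y(s)|+|y(t)|)$. Taylor's formula then gives (NF).

For $K=\pm\eta\, x/|x|^{\alpha+1}$ with $\eta$ small, the second condition holds for all $T$, by the bootstrap of Bardos and Degond [1]. As long as the integral is at most $1/2$, two characteristics that meet at time $t$ satisfy $t|\dot y(t)|\le2|y(0)|$. Hence $\|\rho(t)\|_\infty\le C(1+t)^{-3}$ and $\|\nabla E(t)\|_\infty\le C\eta(1+t)^{-\alpha-1}$, so the integral is at most $C\eta$.

### Method

As in [2, 9], we compare trajectories up to a stopping time. The difficulty is to bound the probability of very close encounters in the interacting system. Graß does this by showing that shifting a few particles barely affects the others. For $\alpha$ near $2$, a single encounter can amplify a shift by almost $N$.

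We remove this amplification by describing each cluster of close encounters through its relative positions and velocities *at the encounter times*. These coordinates are modelled on Lanford's collision trees [12], and in them the whole $N$-body problem is well conditioned.

We then replace the paths of a few tagged particles by prescribed ones. The other initial data are adjusted so that their close encounters are unchanged. This adjustment preserves probability up to a constant, which gives a density bound for the tagged coordinates (Proposition 7). The coordinates are chosen at random so that the choice is stable, in the manner of the exponential mechanism of [14].

## 2. A stopping time

Constants $C,c>0$ do not depend on $N$ or on the configuration, and $N$ is large.

**A free phase.** Extend particles and characteristics to $[-t_0,0]$ by free motion. Condition (NF) survives if $t_0>0$ is small. Indeed, the phase-space distance $w$ of two characteristics is comparable at all times, and (NF) is equivalent to $|y(s)|+|y(t)|\ge c|t-s|w$. For small $|t-s|$ this follows from Taylor's formula. Otherwise, moving an endpoint by $t_0$ changes both sides by $O(t_0w)$.

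We shift time and rename $T$. From now on $K$ and $E$ are switched off on $[0,t_0]$, and we suppress this in the notation.

**Parameters.** Put $\beta=2-\alpha$, $\gamma=\min(\varepsilon,\beta)/100$, and
$$\Lambda=N^\gamma,\quad \sigma_0=N^{-1/2}\Lambda^{1/16},\quad \sigma=N^{-1/2}\Lambda^{1/8},\quad \ell=\Lambda^{-1/100},\quad\theta=N^{-\beta/4},\quad L=\lceil16/\gamma\rceil.$$
Note that $\sigma^\beta\le\theta\le\Lambda^{-25}$. *Grid times* are the multiples of $h=t_0N^{-10}$.

Write $|y|_r=\max(|y|,r)$. Let $K^r(y)=(1-\chi(y/r))K(y)$, where $0\le\chi\le1$ is smooth, equals $1$ for $|y|\le1/2$, and vanishes for $|y|\ge1$.

**Pair quantities.** For $e=\{i,j\}$ let $y_e=x_i-x_j$ and $z_e=z_i-z_j$. Define
$$a_e=N^{-1}|y_e|^{-\alpha-1},\qquad \hat a_e=N^{-1}|y_e|^{-3}.$$
At a time $t$, define
$$A_e=\int_0^ta_e,\qquad A^\ell_e=\int_0^ta_e\mathbf 1_{|y_e|\le\ell},\qquad u_e=\int_0^t\hat a_e,\qquad \kappa_e=\frac{C_K}N\int_0^t|y_e|^{-\alpha}.$$
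We shall often use
$$a_e\le\theta\hat a_e+N^{-1/4},\qquad |K(y)-K(y')|\le C|y-y'|\big(|y|^{-\alpha-1}+|y'|^{-\alpha-1}\big).\tag{3}$$

A pair is *stiff* if $u_e\ge\Lambda$, *loud* if $\kappa_e\ge\sigma_0$, and *linked* if it is stiff or loud. Put
$$\kappa_i=\sum_j\kappa_{ij}\mathbf 1_{\kappa_{ij}>\sigma_0},\qquad P=\{i:\ u_{ij}>\Lambda\text{ for some }j\}.$$
Let $\mu_e$ be the probability measure $\hat a_e\,ds/u_e$ on $[0,t]$, and let
$$d(e,e')=\iint|s-s'|\,\mu_e(ds)\,\mu_{e'}(ds').$$
Finally, let $\Pi$ be the projection onto the ball of radius $\sigma_0$, and set
$$R_i(t)=\sum_{j\ne i}\Pi\Big(\frac1N\int_0^tK(x_i-x_j)\Big)-\int_0^tE(x_i).$$

**Good times.** A time $t$ is *good* if the following conditions hold at every time in $(0,t]$.

- **(G1)** The graph of pairs with $u_e>\Lambda$ or $\kappa_e>\sigma_0$ has components of size at most $L$.
- **(G2)** If $e,e'$ lie on a simple cycle all of whose edges have $u\ge\lambda$, then $\lambda\,d(e,e')\le2T\Lambda$. A single pair, traversed twice, counts as a cycle.
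- **(G3)** $u_e\le N\Lambda$ for every $e$.
- **(G4)** For every $i$,
$$\sum_j\min(u_{ij},\Lambda)\le\Lambda^2,\quad\sum_j\min(A^\ell_{ij},\Lambda^{-1})\le\ell^{\beta/2},\quad\sum_{j\in P}\min(A_{ij},\Lambda^{-1})\le\Lambda^{-3/4}.$$
- **(G5)** $|R_i|\le\sigma$ for every $i$.

Let $t_*\in(0,T]$ be the supremum of the good times, and let $t^*=\max(t_*,t_0)$.

Let $\Omega_0$ be the event that all $z_i(0)$ lie in $\operatorname{supp}f_0$, that $|y_e|\ge N^{-2}$ on $[0,t_0]$ for every $e$, and that
$$\Big|\frac1N\sum_jK^\ell(x-\bar x_j(s))-K^\ell*\rho(s,x)\Big|\le\sigma_0,\qquad\frac1N\sum_j|x-\bar x_j(s)|_\ell^{-\alpha-1}\le C\tag{4}$$
for all $s\le T$ and all $x$ in a large fixed ball. Two free particles come within $N^{-2}$ with probability $O(N^{-4})$. Hoeffding's inequality on a polynomial net handles (4). Thus $\mathbb P(\Omega_0^c)\le CN^{-2}$. We work on $\Omega_0$ throughout.

**Lemma 2.** *The time $t_*$ is good, and if $t_*<T$ the solution continues beyond it. For $t\le t_*$ the following hold.*

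*(a) $|z_i(t)-\bar z_i(t)|\le C(\sup_{s\le t}|R_i(s)|+\kappa_i)\le CN^{-\beta}\Lambda$. In particular, positions and velocities are bounded.*

*(b) $|y_e(t)|\ge N^{-2}$.*

*(c) $\sum_ja_{ij}(t)\mathbf 1_{|y_{ij}(t)|>\ell}\le C$. Moreover, with $j$ restricted to $u_{ij}\le9\Lambda$,*
$$A_{ij}\le C\theta\Lambda,\qquad\sum_jA^\ell_{ij}\le\ell^{\beta/2},\qquad\sum_jA_{ij}\le C,\qquad\sum_{j\in P}A_{ij}\le\Lambda^{-3/4}.$$

*(d) $\int_0^t|\dot v_i|\le C$.*

*Proof.* First let $t<t_*$. By (G2) for a single pair, together with (G3), there is $s_0$ such that
$$\int_0^t|y_e|^{-3}\big(|s-s_0|+N^{-1}\big)\,ds\le CN\Lambda.$$
Since $\alpha>3/2$, Hölder's inequality gives
$$\int_0^t|y_e|^{-\alpha}\le C(N\Lambda)^{\alpha/3}N^{(2\alpha-3)/3}.$$
Hence $\kappa_e\le CN^{-\beta}\Lambda$, and by (G1) the same bound holds for $\kappa_i$. Now
$$v_i(t)-v_i(0)=\int_0^tE(x_i)+R_i(t)+O(\kappa_i),$$
so Gronwall's lemma gives (a).

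Bounded speeds have the following consequence. If $t\ge t_0$, $s\le t$ and $|y_e(s)|\le r\le C$, then
$$|y_e|\le Cr\ \text{ on a subinterval of }[0,t]\text{ of length }cr\text{ that contains }s.\tag{5}$$
Thus $|y_e|^{-2}\le CNu_e$, and (G3) gives (b).

Part (c) follows from (a), (3), (4) and (G4). For (d), at most $L$ pairs at $i$ have $u_{ij}>\Lambda$, and each contributes $\kappa_{ij}=o(1)$. The other pairs contribute at most $C\sum_j A_{ij}\le C$.

By (a) and (b) the solution continues past $t_*$. Conditions (G1)–(G5) pass to the limit $t\uparrow t_*$. ∎

We also need a Morawetz-type inequality for a single path. Compare [15].

**Lemma 3.** *If $\sup(|y|+|\dot y|)+\int|\ddot y|\le C$ on $[0,t]$ and $z=(y,\dot y)$, then*
$$\Big(\int_0^t|y|^{-\alpha}\Big)^2\le C\int_0^t|y|^{-\alpha-1}|z|^{-2}.$$

*Proof.* We have $\frac{d^2}{ds^2}|y|^{1+\beta}\ge\beta|y|^{\beta-1}|\dot y|^2-C|\ddot y|$, after regularizing $|y|$ at $0$ if necessary. Hence $\int|y|^{\beta-1}|z|^2\le C$. Apply Cauchy–Schwarz. ∎

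## 3. Frames

A *frame* $F$ on a set $S$ of particles is a rooted tree with vertex set $S$, together with a grid time $t_i$ for each $i\in S$. If $i$ has a parent $i^-$, we also call $t_i$ the time $t_e$ of the edge $e=\{i,i^-\}$.

The *data* $B_F=(B_i)_{i\in S}$ of a family of paths are
$$B_i=z_i(t_i)-z_{i^-}(t_i),\qquad\text{and }B_i=z_i(t_i)\text{ for the root}.$$
By Lemma 2 the data lie in a fixed bounded set. All integrals over data are taken over that set.

For any pair $e\subset S$, let
$$\omega_e(s)=\min\big(1,\max_{e'}|s-t_{e'}|\big),$$
where $e'$ runs over the tree path joining the endpoints of $e$. For pairs that are not in a common frame, put $\omega_e=1$.

Write $\|\xi_i\|=\sup(|\xi_i|+|\dot\xi_i|)$. If the position components of the data of $\xi$ vanish, summing along the tree path gives
$$|\xi_i(s)-\xi_j(s)|\le C\,\omega_{ij}(s)\sum_{k\in S}\|\xi_k\|\qquad(i,j\in S).\tag{6}$$
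The *cost* of the frame at time $t$ is
$$\Theta(F)=\sum_{e\subset S}\int_0^t\hat a_e\,\omega_e.$$

**Lemma 4.** *Let $0<t\le t_*$ and $|S|\le2L$. Let $\mathcal F$ be a maximum spanning forest, for the weights $u_e$, of the stiff pairs in $S$. Draw times for its edges independently from the measures $\mu_e$, and round them down to the grid. With probability at least $1/2$, every frame containing $\mathcal F$ with these times has $\Theta\le C_1\Lambda$.*

*Proof.* A pair that is not stiff contributes at most $\Lambda$. A stiff pair $e$ forms, with its path in $\mathcal F$, a cycle whose edges all have $u\ge u_e$. By (G2) and (G3), its expected contribution is at most $\sum_{e'}u_e(d(e,e')+h)\le C\Lambda$. Apply Markov's inequality. ∎

Call $S$ *closed* if $u_{ij}\le\Lambda$ and $\kappa_{ij}\le\sigma_0$ whenever $i\in S$ and $j\notin S$.

A frame on at most $2L$ particles is *admissible at* $t\in[t_0,t^*]$ if all its times are at most $t$, and one of the following holds:

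- $t=t_0$;
- at time $t$, the set $S$ is closed and $\Theta(F)\le C_1\Lambda$.

Admissibility persists when $t$ is decreased, as long as $t$ is at least $t_0$ and at least every time of the frame. Let $\mathcal A_F\subset\Omega_0$ be the event that $F$ is admissible at $t^*$.

**Lemma 5.** *Let $F$ be admissible at $t$ for two solutions $x,x'$ of (1). Let $\delta y$ and $\delta v$ be the position and velocity components of the difference of their data. Then, on $[0,t]$, the difference $\xi=x-x'$ satisfies*
$$D:=\sum_{i\in S}\|\xi_i\|\le C(\sigma+|\delta v|+N^2|\delta y|).$$

*Proof.* Since $S$ is closed, (G5) shows that the impulse on $i\in S$ from outside $S$ is $\int E(x_i)+O(\sigma)$. We bound the difference of the internal forces by (3), (6), (G3) and the cost. This gives
$$\dot\xi_i(s)-\dot\xi_i(s')=\int_{s'}^s\big(E(x_i)-E(x_i')\big)+O\big(\sigma+\theta\Lambda D+N^2|\delta y|\big).\tag{7}$$
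If $t=t_0$ there are no forces, and (7) is trivial.

Apply Gronwall's lemma in both time directions from $t_i$, proceeding from the root to the leaves. The term $\theta\Lambda D$ is absorbed in the left side. ∎

**Reference paths.** Partition the space of data into cubes of side $N^{-3}$. For each frame, grid time $t$ and cube, choose one solution for which the frame is admissible at $t$ and has data in that cube, if such a solution exists. Keep its paths $X_k$, $k\in S$, on $[0,t]$, and extend them affinely to $[0,T]$.

This defines a deterministic family of at most $N^C$ paths, each with $\sup(|X|+|\dot X|)+\int|\ddot X|\le C$. By Lemma 5, every other such solution satisfies
$$|x_k-X_k|\le C\sigma\quad\text{on }[0,t].\tag{8}$$

The next lemma is the only place where (NF) is used.

**Lemma 6.** *Fix a frame $F$, a pair $e\subset S$ containing its root, and a time $s$. Let $b(s,B)$ be the infimum of $|y_e(s)|$ over solutions in $\mathcal A_F$ with $t^*\ge s$ and data $B$. Then there is an edge on the tree path of $e$, depending only on $F,e,s$, with the following property. If $v$ denotes the velocity component of its data, and all other components are fixed, then for $r>0$*
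$$|\{v:\ b(s,B)<r\}|\le C\big(r/\omega_e(s)+\sigma\big)^3.$$

*Proof.* Let the path be $i_0,\dots,i_n$, where $i_0$ is the root. Put $s_k=t_{i_k}$ for $1\le k\le n$, and $s_{n+1}=s$. Let $g_k=|s_{k+1}-s_k|$. Choose $k$ to maximize $M^kg_k$, where $M$ is a large constant. Then the later gaps are at most $g_k/M$, the earlier gaps are at most $C_Mg_k$, and $g_k\ge c_M\omega_e(s)$. We use the edge $\{i_{k-1},i_k\}$.

Take two solutions whose data differ only by $\delta v$ in this component, and let $\xi$ be their difference. Since $\xi_{i_l}(s_l)=\xi_{i_{l-1}}(s_l)$,
$$\xi_{i_n}(s)-\xi_{i_0}(s)=\sum_{l=1}^n\int_{s_l}^{s_{l+1}}\dot\xi_{i_l}-\int_{s_1}^s\dot\xi_{i_0}.\tag{9}$$
By Lemma 5, the terms with $l>k$ total at most $Cg_k(\sigma+|\delta v|)/M$, with $C$ independent of $M$. By (7), $\|\xi_{i_l}\|\le C\sigma+o(1)|\delta v|$ for $l<k$.

For the term $l=k$, consider the two characteristics that pass at time $s_k$ through $z_{i_k}(s_k)$ and $z_{i_k}(s_k)-(0,\delta v)$. Let $\zeta$ be the difference of their positions. By Lemma 2(a), they stay within $o(1)$ of the two paths of particle $i_k$. Equation (7) and the uniform continuity of $\nabla E$ then give
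$$\|\xi_{i_k}-\zeta\|\le C\sigma+o(1)|\delta v|.$$
By (NF), $|\zeta(s_{k+1})|\ge cg_k|\delta v|$.

Take $M$ large, and then $N$ large. The right side of (9) then has norm at least $g_k(c|\delta v|-C\sigma)$. Hence the set in question has diameter at most $C(r/\omega_e(s)+\sigma)$. ∎

The sublevel sets of $b$ are analytic, hence Lebesgue measurable. Write $\omega=\omega_e(s)$. Summing over dyadic scales gives
$$\int\max(b,\sigma)^{-\alpha}\,dv\le C\max(\omega,\sigma)^{-\alpha},\qquad\int\max(b,r)^{-3}\,dv\le C\omega^{-3}\log N,\tag{10}$$
where the second bound holds for $r\ge\max(c\sigma\omega,N^{-2})$.

## 4. The density bound

**Proposition 7.** *Fix $m\ge1$. For frames $F_1,\dots,F_m$ on disjoint sets and measurable functions $\Psi_k\ge0$,*
$$\mathbb E\prod_{k=1}^m\Psi_k(B_{F_k})\mathbf 1_{\mathcal A_{F_k}}\le C_m\prod_{k=1}^m\int\Psi_k.$$

*Proof.* Let $S$ be the union of the vertex sets, $V$ its complement, and $B_S$ the joint data. Let $t$ be the maximum of $t_0$ and all the times of the frames. It suffices to prove
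$$\mathbb P(\text{all }F_k\text{ are admissible at }t,\ B_S\in H)\le C|H|\tag{11}$$
for Borel sets $H$ contained in a product of the cubes above.

If $t=t_0$, then $B_S$ is a linear function of $(z_i(0))_{i\in S}$ with unit determinant, and (11) is clear. So assume $t>t_0$. Then $t\le t_*$ on the event in (11). The cubes determine reference paths $X_k$, $k\in S$, that satisfy (8). All quantities below refer to $[0,t]$.

**Step 1: random frames for the other particles.** Let $p=\log^2N$. To any collision-free family of paths $x=(x_i)_{i\in V}$ we associate a random *label* $\mathcal L$, with law $\pi(\mathcal L\mid x)$, as follows.

First draw a graph $\Gamma$ on $V$, including each pair independently with odds $(u_e/3\Lambda)^p$. Then, on each component with at least two vertices, draw a frame with probability proportional to $\Theta^{-p}$. The choice is among all frames on that component that have root time $0$ and edge times at most $t$. Isolated vertices are roots with time $0$. The label consists of $\Gamma$ and these frames.

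Call the label *fit* for a solution if
$$\{e:u_e\ge9\Lambda\}\subset\Gamma\subset\{e:u_e>\Lambda\}$$
among the pairs in $V$, and every frame of the label has $\Theta\le3C_1\Lambda$.

For a solution in the event (11), the label is fit with probability at least $1/2$. Indeed, each pair violates the inclusions with probability at most $3^{-p}$. If the inclusions hold, the components have size at most $L$. Each component then carries at most $N^C$ frames, and by Lemma 4 one of them has cost at most $C_1\Lambda$. So its frame has cost above $3C_1\Lambda$ with probability at most $N^Ce^{-p}$.

Together with $F_1,\dots,F_m$, a fit label partitions all particles into trees of size at most $2L$. Pairs in different trees have $u_e\le9\Lambda$, and every pair satisfies
$$\int\hat a_e\omega_e\le C\min(u_e,\Lambda).\tag{12}$$
This implies
$$\omega_e(s)\le C\sqrt{N\Lambda}\,|y_e(s)|.\tag{13}$$
The bound is clear if $\omega_e(s)\le|y_e(s)|$. Otherwise (5), (12) and the Lipschitz bound on $\omega_e$ give $\omega_e(s)|y_e(s)|^{-2}\le CN\Lambda$, and (13) follows because $\omega_e\le1$.

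**Step 2: a linear estimate.** Fix a fit label. Put $[\xi]_{ij}=|\xi_i-\xi_j|$ if $i,j$ are in the same tree, and $[\xi]_{ij}=|\xi_i|+|\xi_j|$ otherwise. Suppose that $\xi=(\xi_i)_{i\le N}$ has zero data in all trees, and that for $s'\le s$
$$|\dot\xi_i(s)-\dot\xi_i(s')|\le g_i+C\int_{s'}^s\sum_ja_{ij}[\xi]_{ij},\tag{14}$$
with constants $g_i\ge0$. We claim that, for every tree $\mathcal T$,
$$\sum_{i\in\mathcal T}\|\xi_i\|\le C\sum_{i\in\mathcal T}\Big(g_i+\sum_{j\notin\mathcal T}A_{ij}\|\xi_j\|\Big),\tag{15}$$
and that
$$D:=\sum_i\|\xi_i\|\le C\sum_ig_i.\tag{16}$$

By (3), (6) and (12), the terms of (14) with $j\in\mathcal T$ contribute at most $C\theta\Lambda\sum_{k\in\mathcal T}\|\xi_k\|$. By Lemma 2(c), the remaining coefficient of $|\xi_i|$ has bounded integral. Gronwall's lemma from the root to the leaves proves (15).

Let $D_1$ be the part of $D$ that comes from $S$ and from the nontrivial trees in $V$. These particles lie in $S\cup P$. Summing (15) and using Lemma 2(c),
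$$D_1\le C\sum_i g_i+C\Lambda^{-3/4}D.$$
All other $\xi_i$ have zero initial data. Let $D_0(s)$ be the sum of their norms on $[0,s]$. Split the coefficients at distance $\ell$ and use Lemma 2(c) again:
$$D_0(s)\le C\sum_i g_i+CD_1+C\ell^{\beta/2}D+C\int_0^sD_0.$$
Gronwall's lemma gives $D\le C\sum_i g_i+o(1)D$, which proves (16).

The same proof works with $a+a'$ in place of $a$, where $a'$ comes from a second solution in the event (11) for which the same label is fit.

Let $\mathcal U_{\mathcal L}$ be the set of initial configurations in the event (11) for which $\mathcal L$ is fit. Let $\Phi_{\mathcal L}$ map an initial configuration to the data $(B_S,B_V)$ of all trees. By (3) and (16) with $g=0$, the map $\Phi_{\mathcal L}$ is injective on $\mathcal U_{\mathcal L}$.

**Step 3: prescribing the tagged paths.** Consider the auxiliary system
$$\ddot{\tilde x}_i=\frac1N\sum_{j\in V\setminus\{i\}}K(\tilde x_i-\tilde x_j)+\frac1N\sum_{k\in S}K^\sigma(\tilde x_i-X_k),\qquad i\in V.\tag{17}$$
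It depends neither on the label nor on the value of $B_S\in H$. We show that, for each solution $x$ starting in $\mathcal U_{\mathcal L}$, system (17) has a nearby solution $\tilde x=x+\xi$ with the same data $B_V$.

By (8), the paths $(x_i)_{i\in V}$ solve (17) with an additional force $r_i(s)$, where $|r_i|\le C\sigma\sum_{k\in S}a_{ik}$. Multiply this additional force by $1-\eta$, and let $\eta$ increase from $0$ to $1$ while $B_V$ is kept fixed. Put $\xi_k=0$ for $k\in S$.

As long as
$$|\xi_i-\xi_j|<\tfrac12|y_{ij}|,\qquad|\xi_i|<\sigma\qquad(i,j\in V),\tag{18}$$
inequality (14) holds with $g_i=C\sigma\sum_{k\in S}A_{ik}$ for $i\in V$, and $g_i=0$ for $i\in S$.

Let $D_{(i)}$ be the sum of $\|\xi_k\|$ over the tree of $i$. By (15), (16) and Lemma 2(c),
$$\sum_iD_{(i)}\le C\sigma,\qquad\max_iD_{(i)}\le C\theta\Lambda\sigma,\qquad\sum_{i\in P}D_{(i)}\le C\sigma\Lambda^{-3/4}.\tag{19}$$
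By (6) and (13), for $i,j\in V$,
$$\epsilon_{ij}:=\sup_s\frac{|\xi_i-\xi_j|}{|y_{ij}|}\le C\sqrt{N\Lambda}\,\big(D_{(i)}+D_{(j)}\big)\le C\theta\Lambda^2.\tag{20}$$
Thus (18) holds with room to spare.

Moreover, (16) with $g=0$ shows that the derivative of the map from initial values to data is invertible. The implicit function theorem therefore continues the solution to $\eta=1$. Estimates (19) and (20) hold for the resulting $\tilde x$.

**Step 4: comparison of Jacobians.** Let $\tilde\Phi_{\mathcal L}$ map the initial values for (17) to $B_V$. Let $J$ and $\tilde J$ be the absolute Jacobian determinants of $\Phi_{\mathcal L}$ at $x$ and of $\tilde\Phi_{\mathcal L}$ at $\tilde x$. We claim that
$$0<\tilde J\le CJ.\tag{21}$$

Write the two linearized systems as $\ddot\zeta=M_0(s)\zeta$ and $\ddot\zeta=M_1(s)\zeta$. Extend the second to all $N$ particles by $\ddot\zeta_k=0$ for $k\in S$. This does not change its determinant.

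Let $M_\eta=(1-\eta)M_0+\eta M_1$. Let $\mathsf B_\eta$ be the matrix that maps initial values to data for $\ddot\zeta=M_\eta\zeta$. Every such system satisfies (14), so $\mathsf B_\eta$ is invertible.

We use three further linear maps:

- $U(s)$ maps initial values to the positions at time $s$.
- $W(s)$ maps a velocity jump at time $s$ to the data of the solution that vanishes before $s$.
- $G(s)=-U(s)\mathsf B_\eta^{-1}W(s)$ maps a velocity jump at time $s$ to the positions, at that same time, of the solution with zero data.

Duhamel's formula gives $\partial_\eta\mathsf B_\eta=\int_0^t W(M_1-M_0)U\,ds$. Hence
$$\partial_\eta\log|\det\mathsf B_\eta|=-\int_0^t\operatorname{tr}\big[G(s)(M_1-M_0)(s)\big]\,ds.\tag{22}$$

Apply (16) and (6) to a unit jump in the velocity of particle $i$. For almost every $s$, the $3\times3$ blocks of $G$ satisfy
$$|G_{ji}|\le C,\qquad|G_{ii}-G_{ji}|\le C\omega_{ij}.$$
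The pairs that meet $S$ therefore contribute at most $C\sum_{k\in S}\sum_j\int a_{kj}\omega_{kj}\le C$ to (22).

By (K) and (18), the pairs in $V$ contribute at most
$$C\sum_{i,j\in V}\int a_{ij}\,\omega_{ij}\,\frac{|\xi_i-\xi_j|}{|y_{ij}|}.$$
The part with $|y_{ij}|\ge N^{-1/4}$ is at most $CN^{1/4}\sigma$, by (19). On the rest, $a_{ij}\le\theta\hat a_{ij}$. There (12), (G4), (19) and (20) give the bound $C\theta\sqrt{N\Lambda}\,\Lambda^2\sigma\le C\theta\Lambda^3$. Both bounds are $o(1)$, and (21) follows.

**Step 5: comparison of weights.** By (20), passing from $x$ to $\tilde x$ multiplies $u_e$ by a factor $e^{O(\epsilon_e)}$. It multiplies the cost of every frame on a given component by $e^{O(\max\epsilon_e)}$, where the maximum is over pairs in that component.

A pair with $u_e\le\Lambda$ is absent from $\Gamma$. For $\tilde x$, its absence has probability at least $1-(2/3)^p$. Each particle belongs to at most $L$ pairs with $u_e>\Lambda$. Therefore
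$$\frac{\pi(\mathcal L\mid\tilde x)}{\pi(\mathcal L\mid x)}\ge\frac12\exp\Big(-Cp\sqrt{N\Lambda}\sum_{i\in P}D_{(i)}\Big)\ge\frac12\exp\big(-Cp\Lambda^{-1/8}\big)\ge\frac14.\tag{23}$$

On a large fixed ball put $\hat f=f_0+N^{-1}$, and put $\hat f=0$ outside it. By (D), $|\nabla\log\hat f|\le CN^{1/3}$ in the ball. Since $\sum_i\|\xi_i\|\le C\sigma$,
$$\prod_{i=1}^Nf_0(z_i(0))\le C\prod_{i\in V}\hat f(\tilde z_i(0)).\tag{24}$$

**Step 6: integration.** By Step 1, the probability in (11) is at most
$$2\sum_{\mathcal L}\int_{\mathcal U_{\mathcal L}}\pi(\mathcal L\mid x)\,f_0^{\otimes N}.$$
Change variables by the injective map $\Phi_{\mathcal L}$, and use (21), (23) and (24). We obtain the bound
$$C\sum_{\mathcal L}\int_HdB_S\int dB_V\sum_{\substack{\tilde Z:\ \tilde\Phi_{\mathcal L}(\tilde Z)=B_V\\ \tilde J(\tilde Z)\ne0}}\frac{\pi(\mathcal L\mid\tilde x)\,\hat f^{\otimes V}(\tilde Z)}{\tilde J(\tilde Z)}.$$
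Here $\tilde Z$ ranges over the initial values whose solution $\tilde x$ of (17) exists without collisions on $[0,t]$.

By the area formula, and since $\sum_{\mathcal L}\pi(\mathcal L\mid\tilde x)=1$, this is at most
$$C|H|\Big(\int\hat f\Big)^{|V|}\le C|H|(1+C/N)^N\le C|H|.\qquad∎$$

## 5. Probability estimates

From now on all pair quantities are evaluated at $t_*$.

### Witness trees

Define
$$\psi^{(1)}(z)=\frac{\mathbf 1_{|y|\ge N^{-2}}}{N\Lambda|y|^3},\qquad\psi^{(2)}(z)=\frac{C_2}{N^2\sigma_0^2}\,|y|^{-\alpha-1}|z|^{-2}.$$

Let $S$ be closed and connected by linked pairs, with $|S|\le2L$. Take a maximum spanning forest of its stiff pairs, and call these edges *type 1*. Extend it to a spanning tree by loud pairs, and call the added edges *type 2*.

Let $\psi_e$ be the function corresponding to the type of $e$, and put $q_e=\int_0^{t_*}\psi_e(z_e(s))\,ds$. For type 1, $q_e=u_e/\Lambda\ge1$. For type 2, Lemmas 2(d) and 3 give $q_e\ge(\kappa_e/\sigma_0)^2\ge1$ if $C_2$ is large.

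Draw the edge times independently with densities $\psi_e(z_e(s))/q_e$, and round them down. By Lemma 2(b), $\psi_e(z_e(s))$ varies by at most a factor $2$ on a grid interval. By Lemma 4, the resulting frame is admissible at $t^*$ with probability at least $1/2$. Hence, for any root and any root time at most $t^*$,
$$\prod_eq_e\le C\sum_{(t_e)}\mathbf 1_{\mathcal A_F}\prod_eh\,\psi_e(z_e(t_e)).\tag{25}$$

We shall sum (25) over all possible trees and types, and apply Proposition 7. Summing over the name and the time of a non-root vertex, and integrating over its data, produces the factor
$$C\Lambda^{-1}\log N\ \text{ for type 1},\qquad C\Lambda^{-1/8}\ \text{ for type 2}.\tag{26}$$
A root with time $0$ produces the factor $CN$.

### Three exceptional events

**Lemma 8.** *Outside an event of probability $C\Lambda^{-1/2}$, the linked graph has components of size at most $L$, and the inequalities in (G2) and (G3) are strict at $t_*$.*

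*Proof.* **Large components.** Suppose that a linked component has more than $L$ vertices. Adding components of the graph in (G1) one at a time, we find a closed connected set $S$ with $L<|S|\le2L$. By (25) and (26), this has probability at most $CN\Lambda^{-L/8}\le C/N$. We exclude this event.

**Equality in (G3).** In this case a maximum spanning forest contains an edge with $q_e\ge N$. By (25) and (26), the probability is at most $C\Lambda^{-1}\log N$.

**Equality in (G2).** Let $\lambda$ be the minimum of $u$ on a cycle where equality holds. Since $d\le T$, we have $\lambda\ge2\Lambda$, so the cycle is stiff. Take a witness tree on its linked component. We claim that for every choice of edge times, some stiff pair $e$ satisfies
$$\int_0^{t_*}\hat a_e\omega_e\ge c_0\Lambda,\tag{27}$$
where $c_0$ is a small constant.

Suppose not. Then $\int|s-t_{e'}|\,\mu_e(ds)\le Cc_0\Lambda/\lambda$ for every edge $e$ of the cycle and every $e'$ on the tree path of $e$. For a single pair this already contradicts the equality.

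For a longer cycle, the tree paths of its edges cannot be split into two nonempty families that share no edge. Indeed, the paths sum to zero modulo $2$, so each family would sum to zero. A proper nonempty subset of the cycle would then have no boundary, which is impossible.

We may therefore chain through shared edges. This gives $d\le CLc_0\Lambda/\lambda$ for any two edges of the cycle, which contradicts the equality if $c_0$ is small. The claim is proved.

Fix $e$ as in (27). The times with $\omega_e\le c_0\Lambda/(2u_e)$ contribute at most half of the right side. By (G3), only $O(\log N)$ dyadic scales remain. So for some dyadic $\tau\in[c\Lambda/u_e,1]$,
$$\int_{\tau/2<\omega_e\le\tau}\hat a_e\ge\frac{c\Lambda}{\tau\log N}.$$
Put
$$Y_{e,\tau}=\frac1N\int_0^{t^*}\mathbf 1_{\tau/4\le\omega_e\le2\tau}\,|y_e|_{\sigma\tau}^{-3}.$$
If $|y_e|\ge\sigma\tau$ throughout the previous integral, then $Y_{e,\tau}\ge c\Lambda/(\tau\log N)$. Otherwise (5) gives $Y_{e,\tau}\ge c/(N\sigma^2\tau^2)$. In both cases $Y_{e,\tau}\ge c/(N\sigma^2\tau)$.

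Every edge on the tree path of $e$ has $q\ge u_e/\Lambda\ge c/\tau$. Consequently
$$\Big(\prod q\Big)^{-1}\le CN\sigma^2\tau^2\,Y_{e,\tau}.$$
Divide (25) by $\prod q$ and insert this bound, summed over $e$ and $\tau$. In each term, root the tree at an endpoint of $e$, with time $0$. Admissibility does not depend on the root.

Now bound $|y_e(s)|$ from below by $b(s,B_F)$ and apply Proposition 7. The edges on the tree path of $e$ have type 1, so their weights do not depend on velocities. We may therefore integrate first in the velocity supplied by Lemma 6.

The relevant times $s$ have measure at most $C\tau$. By (10), $Y_{e,\tau}$ then contributes at most $C\log N/(N\tau^2)$. The total probability is at most
$$CN\cdot\frac{\log N}\Lambda\cdot\sum_\tau\sigma^2\log N\le C\Lambda^{-3/4}\log^3N.\qquad∎$$

### Equidistribution

Put
$$w_j=1+\Lambda\mathbf 1_{j\in P}+\kappa_j/\sigma_0.$$
Let $\phi(s,z)\ge0$ be a deterministic function of a grid time and a point of the bounded region of phase space. Set
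$$\phi_j=\sum_{s\le t^*}\phi(s,z_j(s)),\qquad\nu=N\sum_s\int\phi(s,z)\,dz.$$

**Lemma 9.** *For every $M$, the probability that all linked components have size at most $L$ and*
$$\sum_j\min(1,w_j\phi_j)>\ell^{-\beta/4}(1+\nu)$$
*is at most $C_MN^{-M}$, uniformly in $\phi$.*

*Proof.* For a linked component $S$ of size at most $L$, let $Y_S=\sum_{j\in S}w_j\phi_j$. We first construct deterministic functions $\Psi_F$ such that
$$Y_S\le\sum_{F\text{ on }S}\Psi_F(B_F)\mathbf 1_{\mathcal A_F},\qquad\sum_{\text{all }F}\int\Psi_F\le C\nu\log N.\tag{28}$$
For the term $w_j\phi(s,z_j(s))$, use (25) with root $j$ and root time $s$. The root now produces the factor $\nu$. We treat the parts of $w_j$ in turn.

- The constant $1$ is covered by (26).
- If $j\in P$, the tree has an edge of type 1. Its factor $C\Lambda^{-1}\log N$ pays for the weight $\Lambda$.
- Let $\{j,k\}$ be loud, with $j$ and $k$ in different stiff components. Choose the tree to contain this pair, and use $\kappa_{jk}/\sigma_0\le q_{jk}$.
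- Let $j$ and $k$ be in the same stiff component, and let $e'$ be an edge on their tree path. Then $u_{jk}\le u_{e'}$. Since $\sigma^{1+\beta}\Lambda\le\sigma_0$,
$$\frac{\kappa_{jk}}{\sigma_0}\le Cq_{e'}+\frac C{N\sigma_0}\int_0^{t_*}|y_{jk}|_\sigma^{-\alpha}.$$
The first term is covered by (25). In the second, bound $|y_{jk}|$ from below by $b$ and integrate first in the velocity supplied by Lemma 6. By (10), this costs at most $C\sigma^{1-\alpha}/(N\sigma_0)\le C$.

This proves (28).

Distinct components are disjoint, so Proposition 7 gives, for each fixed $m$,
$$\mathbb E\sum_{S_1,\dots,S_m\text{ distinct}}\ \prod_{k}\min(1,Y_{S_k})\le C_m(\nu\log N)^m.$$
The sum on the left is at least $\big(\sum_S\min(1,Y_S)-m\big)_+^m$. When all components have size at most $L$, we also have $\sum_j\min(1,w_j\phi_j)\le L\sum_S\min(1,Y_S)$. Since $\ell^{-\beta/4}$ is a positive power of $N$, Markov's inequality with $m$ large finishes the proof. ∎

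## 6. Proof of Theorem 1

We exclude the event of Lemma 8, and show that with high probability (G4) and (G5) are also strict at $t_*$.

By Lemma 4, the linked component of each particle $i$ carries a frame that is admissible at $t^*$. Apply (8) at the last grid time not exceeding $t^*$. This gives a path $X$ in the deterministic reference family with $|x_i-X|\le C\sigma$ on $[0,t^*]$.

Put $\mathsf a(y)=|y|_\sigma^{-\alpha-1}\mathbf 1_{|y|\le\ell}$. Outside an event of probability $O(N^{-1})$, for every $i$,
$$\sum_j\min(1,w_j\varphi_j)\le C\ell^{-\beta/4}(1+\nu)\tag{29}$$
for each of the following four choices. All time integrals are over $[0,t^*]$.

$$\begin{array}{lll}
\text{(i)}&\varphi_j=1/N,&\nu=1;\\[1mm]
\text{(ii)}&\varphi_j=\sigma^2\int|y_{ij}|_\sigma^{-3},&\nu=N\sigma^2\log N;\\[1mm]
\text{(iii)}&\varphi_j=\frac1N\int|y_{ij}|_\sigma^{-\alpha-1},&\nu=1;\\[1mm]
\text{(iv)}&\varphi_j=\frac{\sigma}{N\sigma_0}\int\big(\mathsf a(y_{ij})+\mathsf a(X-\bar x_j)\big),\quad&\nu=\ell^\beta\sigma/\sigma_0.
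\end{array}$$

To obtain (29), replace $x_i$ by $X$, enlarge $\ell$ to $2\ell$, and replace the integrals involving $x_j$ by grid sums. This costs only a constant factor. The term involving $\bar x_j$ is a function of $z_j(0)$, and its integral is bounded using the volume preservation of the characteristic flow. Now apply Lemma 9 and take a union bound over the $N^C$ reference paths.

### Condition (G4)

We have $\min(u_{ij},\Lambda)\le C\Lambda\min(1,\varphi_j)$ for choice (ii). This is clear if $|y_{ij}|\ge\sigma$ at all times, and otherwise (5) gives $\varphi_j\ge c$. The first sum in (G4) is therefore at most $C\Lambda^{3/2}$.

For the other two sums, the pairs linked to $i$ contribute at most $L/\Lambda$. For the remaining pairs, the times with $|y_{ij}|\le\sigma$ contribute at most $\sigma^\beta\Lambda^2\le\Lambda^{-1}$ in total.

Choice (iv) now bounds the second sum by
$$C\ell^{-\beta/4}(\sigma_0/\sigma+\ell^\beta)\le C\ell^{3\beta/4}.$$
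Choice (iii), together with $w_j\ge\Lambda$ on $P$, bounds the third sum by $C\ell^{-\beta/4}\Lambda^{-1}$. All three inequalities in (G4) are thus strict.

### Condition (G5)

Choice (i) gives
$$\frac1N\sum_j\kappa_j\le C\ell^{-\beta/4}\sigma_0.\tag{30}$$

Let $\bar R(s)=\max_i\sup_{s'\le s}|R_i(s')|$. Fix $i$ and $s\le t_*$. Up to an error $O(\sigma_0)$, we may discard from $R_i(s)$ the pairs linked to $i$. On the other pairs, $\Pi$ acts as the identity. Split
$$K=(K-K^\sigma)+K^\ell+K^{\rm mid},\qquad K^{\rm mid}=K^\sigma-K^\ell,$$
and split $E$ in the same way.

*The inner part.* By (G4), it contributes at most $C\sigma^{1+\beta}\Lambda^2=o(\sigma)$.

*The outer part.* Restore the discarded terms, at a cost $O(\ell^{-2}/N)$, and replace $x_j$ by $\bar x_j$. By (4), Lemma 2(a) and (30), the contribution is at most
$$C\sigma_0+C\int_0^s\bar R+\frac{C\ell^{-3}}N\sum_j\kappa_j\le o(\sigma)+C\int_0^s\bar R.$$

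*The middle part.* Put
$$I_j=\frac1N\int_0^sK^{\rm mid}(x_i-x_j),\qquad\bar I_j=\frac1N\int_0^sK^{\rm mid}(X-\bar x_j).$$
For pairs not linked to $i$, we have $I_j=\Pi I_j$. So the particle sum equals $\sum_j\Pi I_j+O(\sigma_0)$. Also
$$|K^{\rm mid}(y)-K^{\rm mid}(y')|\le C|y-y'|\big(\mathsf a(y)+\mathsf a(y')\big),\qquad|x_i-X|+|x_j-\bar x_j|\le C\sigma w_j.$$
Choice (iv) therefore yields
$$\sum_j|\Pi I_j-\Pi\bar I_j|\le C\sigma_0\sum_j\min(1,w_j\varphi_j)\le C\ell^{-\beta/4}(\sigma_0+\ell^\beta\sigma)=o(\sigma).$$

For fixed $X$ and $s$, the variables $\bar I_j$ are independent and identically distributed. Lemma 3 and the bounds on $f$ give $\mathbb E|\bar I_j|^2\le CN^{-2}$. The projection thus changes the mean of their sum by at most $C/(N\sigma_0)\le C\sigma_0$.

Apply Bernstein's inequality, with a union bound over reference paths and grid times. Outside an event of probability $O(N^{-1})$,
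$$\Big|\sum_j\Pi\bar I_j-\int_0^s(K^{\rm mid}*\rho)(X)\Big|\le C\sigma_0\log^2N=o(\sigma)$$
for every reference path $X$ and every $s\le T$. The variation within one grid interval is negligible. Finally, replacing $X$ by $x_i$ in the last integral costs at most $C\ell^\beta\sigma$.

Adding the three parts, we get $\bar R(s)\le o(\sigma)+C\int_0^s\bar R$. Gronwall's lemma gives $\bar R(t_*)=o(\sigma)$.

### Conclusion

With probability at least $1-C\Lambda^{-1/2}$, the linked components at $t_*$ have size at most $L$, and (G2)–(G5) are strict there.

A pair that is not linked at $t_*$ remains unlinked for a short time, so (G1) persists. Shortly after $t_*$, the set $P$ can acquire only endpoints of pairs that are stiff at $t_*$. Lemma 9, and hence our bound on the third sum in (G4), holds without change if these endpoints are included in $P$, since the proof used only the presence of a type 1 edge. All other quantities are continuous in time.

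If $t_*<T$, there would therefore be a later good time. Hence $t_*=T$. Lemma 2(a) and (30) now give
$$\max_i\sup_{t\le T}|z_i-\bar z_i|\le CN^{-\beta}\Lambda,\qquad\frac1N\sum_i\sup_{t\le T}|z_i-\bar z_i|\le C\sigma.$$
This proves Theorem 1. ∎

## 7. What remains open

At $\alpha=2$, the factors $\theta$ and $\ell^\beta$ are no longer small. An encounter at distance $N^{-1/2}$, which a typical particle experiences, then changes a perturbation by a relative amount of order one. Steps 2–4 of Proposition 7 fail, so the Coulomb case needs a further idea.

Condition (NF) enters only through Lemma 6. Removing it would require treating flows in which many pairs refocus and meet a second time.

## References

1. C. Bardos and P. Degond, Global existence for the Vlasov–Poisson equation in 3 space variables with small initial data, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 2 (1985).
2. N. Boers and P. Pickl, On mean field limits for dynamical systems, *J. Stat. Phys.* 164 (2016).
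3. W. Braun and K. Hepp, The Vlasov dynamics and its fluctuations in the 1/N limit of interacting classical particles, *Comm. Math. Phys.* 56 (1977).
4. D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.
5. R. L. Dobrushin, Vlasov equations, *Funct. Anal. Appl.* 13 (1979).
6. M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov–Poisson equation and fluctuations, arXiv:2608.04104.
7. M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov–Poisson system, arXiv:2504.01471.
8. X. Feng and Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov–Poisson–Fokker–Planck equations, arXiv:2609.08640.
9. P. Graß, *Microscopic derivation of Vlasov equations with singular potentials*, dissertation, LMU München, arXiv:2105.06509.
10. M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).
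11. N. Jiang and J. Wu, Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov–Poisson–Fokker–Planck equation, arXiv:2610.40422.
12. O. E. Lanford, Time evolution of large classical systems, *Lecture Notes in Physics* 38, Springer, 1975.
13. D. Lazarovici and P. Pickl, A mean field limit for the Vlasov–Poisson system, *Arch. Ration. Mech. Anal.* 225 (2017).
14. F. McSherry and K. Talwar, Mechanism design via differential privacy, *Proc. 48th IEEE FOCS* (2007).
15. P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.
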